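\documentclass{article}
\usepackage{theorem,amsmath,amssymb}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Co}{Corollary}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\cal D}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{On the regularity of $L_{3,\infty}$-solutions of the Navier--Stokes system in domains with vertices and edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The paper is concerned with the nonstationary Navier--Stokes system with the no-slip condition in
three-dimensional domains with singular boundary points. It is proved that a weak solution which is bounded in $L_3$
is regular up to the boundary. This extends the theorem of Escauriaza, Seregin and \v Sver\'ak to all bounded convex
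domains, to Lipschitz polyhedra and to Lipschitz domains with conical points, without any restriction on the angles.
The proof rests on a new backward uniqueness theorem for flows in an arbitrary Lipschitz cone.
\end{abstract}

\section*{Introduction}

We study weak solutions of the problem
\begin{eqnarray} \label{ns1}
&& \partial_t u-\Delta u+(u\cdot\nabla)u+\nabla p=0,\quad \nabla\cdot u=0\ \mbox{ in }\D\times(0,T),\\ \label{ns2}
&& u=0\ \mbox{ on }\partial\D\times(0,T),
\end{eqnarray}
where the boundary of the domain $\D\subset\R^3$ may contain conical points, edges and polyhedral vertices.
Our aim is to show that the velocity cannot blow up, at such a point or anywhere else, as long as
\begin{equation} \label{L3}
u\in L_\infty\big(0,T;L_3(\D)\big).
\end{equation}
This is the limiting case of the Ladyzhenskaya--Prodi--Serrin condition.

The linearized problem in a cone was investigated by Kozlov and Rossmann. They proved solvability in weighted
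Sobolev spaces \cite{kr-16} and described the solutions at infinity and near the vertex \cite{kr-inf}, \cite{kr-vertex}.
For the Stokes operator in Lipschitz domains, we refer to \cite{bs-95}, \cite{shen-12}, \cite{shen-26}, \cite{tol-18}.
Such linear estimates yield regular solutions of (\ref{ns1}), (\ref{ns2}) for a short time or for data which are small
in $L_3$. They do not reach the condition (\ref{L3}), which contains no smallness. In the whole space, the regularity of
solutions satisfying (\ref{L3}) was proved by Escauriaza, Seregin and \v Sver\'ak \cite{ess-03}. Seregin \cite{ser-05}
extended the theorem to a flat boundary, and Mikhailov and Shilkin \cite{ms-06} to a curved one. Refinements for the
half-space and for domains of class $C^2$ are given in \cite{bs-17}, \cite{ab-20}. As far as we know,
the question has remained open even for a cube.

There is a definite obstruction. In \cite{ess-03}, \cite{ser-05}, \cite{ms-06}, one magnifies a singularity and obtains a flow which
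vanishes at the final time. Its vorticity is then shown to be zero by a backward uniqueness theorem for the heat
operator in a half-space. That theorem requires no boundary conditions, which is essential since the vorticity
has none. At a vertex or an edge, the half-space is replaced by a cone. Li and \v Sver\'ak \cite{ls-12} proved
backward uniqueness in circular cones with opening greater than about $109.5^\circ$. However, an example of Escauriaza
(see \cite{ls-12}) shows that it is \underline{false} for openings less than $90^\circ$. Thus, the no-slip condition, and with it the nonlocal
pressure, must enter the argument.

In Section 1, we introduce the domains {\em of conical type} and collect some facts on strong solutions. Every bounded
Lipschitz domain whose boundary is locally, up to a $C^1$-diffeomorphism, the graph of a difference of convex functions
is of conical type. This includes convex domains, polyhedra with plane or curved faces, domains with conical points and
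$C^1$-domains.

Section 2 is the main part of the paper. There we consider a solution in $K\times(-\infty,0)$, where $K$ is an
arbitrary Lipschitz cone, such that
\[
\|u(t)\|_{L_2(K)}+|t|^{1/2}\,\|\nabla u(t)\|_{L_2(K)}\le C\,|t|^{1/4}.
\]
We prove that $u=0$ if this solution is concentrated in the region $|x|=O(|t|^{1/2})$ (Theorem \ref{t1}). In
particular, there is no self-similar blow-up with a profile of finite energy and finite Dirichlet integral in any
Lipschitz cone. For $\R^3$, this goes back to \cite{nrs-96}.

The idea is to continue $u$ analytically with respect to $r=|x|$. Radial deformations preserve the cone, the boundary
condition and, after a Piola transformation, the equation $\nabla\cdot u=0$. Hence they never produce a pressure term.
The vanishing of $u$ at $t=0$ is exploited through a coercive estimate on two rays of the complex $t$-plane (Lemma \ref{l4}). It allows us
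to reach a sector $|\arg r|<\kappa_1$ with $\kappa_1>\pi/4$. Inside the cone, the vorticity decays like $e^{-cr^2}$ for
real $r$, and so it vanishes by the Phragm\'en--Lindel\"of principle. The deformations are those of exterior complex
scaling \cite{simon-79}, and proving analyticity by introducing a parameter is a known device (see \cite{ang-90}).

In Section 3, we show that a singularity would produce a nonzero solution of the above kind. Here we select a solution
of almost minimal $L_3$-norm, in the spirit of \cite{kk-11}, \cite{gkp-13}. This gives the main result
(Theorem \ref{t2}):

{\em Let $\D$ be a bounded Lipschitz domain of conical type, and let $u$ be a weak solution of {\em (\ref{ns1}),
(\ref{ns2})} satisfying {\em (\ref{L3})}. Then, for every $t_0>0$, the norm $\|\nabla u(t)\|_{L_2(\D)}$ is bounded on
$[t_0,T]$, and $u$ is H\"older continuous in $\overline{\D}\times[t_0,T]$.}

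The same holds in the corresponding infinite cones and dihedra. Lipschitz domains which are not of conical type
remain outside the scope of the method.

\section{The Navier--Stokes system in rescaled domains}

\subsection{Domains of conical type}

Let $\D\subset\R^3$ be a bounded Lipschitz domain, i.e., locally the region above a Lipschitz graph. A {\em special
Lipschitz domain} has the form $\{x_3>\varphi(x_1,x_2)\}$ after a rotation, where $\varphi$ is Lipschitz on $\R^2$. It is a
{\em Lipschitz cone} if $\varphi$ is positively homogeneous of degree 1. We count $\R^3$ as a Lipschitz cone.

We write $G_k\to G$ if every compact subset of $G$ lies in $G_k$, and every compact subset of
$\R^3\backslash\overline G$ lies outside $G_k$, for large $k$. Let $\lambda_k\to\infty$ and $x_k\in\R^3$. By the
Arzel\`a--Ascoli theorem, a subsequence of the domains $\lambda_k(\D-x_k)$ converges to $\emptyset$, to $\R^3$ or to a special
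Lipschitz domain. The nonempty limits are called {\em limit domains} of $\D$. Their class is invariant under translations
and dilations. By a diagonal argument, every sequence of limit domains has a subsequence which converges to a limit domain or
to $\emptyset$. Every Lipschitz cone is a limit domain of some $\D$.

We say that $\D$ is {\em of conical type} if for every limit domain $G$ there are numbers $\lambda_k\to\infty$ such
that $\lambda_k^{-1}G$ converges to a Lipschitz cone.

\begin{Le} \label{l1}
Suppose that, near every boundary point, $\D$ is $C^1$-diffeomorphic to a set $\{x_3>\varphi_1(x')-\varphi_2(x')\}$ with convex
functions $\varphi_1$, $\varphi_2$. Then $\D$ is of conical type.
\end{Le}

P r o o f.
Convex functions are locally Lipschitz, and rescaling preserves convexity and the Lipschitz constant. Under
rescaling, the diffeomorphism tends to a linear mapping. Hence every limit domain $G\not=\R^3$ is an affine image of a set
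$\{x_3>f_1(x')-f_2(x')\}$ with convex Lipschitz functions $f_j$ on $\R^2$. By convexity,
$\lambda^{-1}f_j(\lambda x')$ converges locally uniformly to a positively homogeneous function as $\lambda\to\infty$.
\hfill $\Box$ \\

Continuous piecewise affine functions are differences of convex functions. So are the positively homogeneous functions
of degree 1 which are of class $C^2$ outside the origin, since they become convex when $C|x'|$ is added. This gives the
examples named in the introduction.

\subsection{An estimate for the Stokes operator}

Let $G$ be one of the domains $\lambda(\D-x)$ or a limit domain. Vector functions on $G$ are extended by zero.
We denote the $L_q$-norm by $\|\cdot\|_q$, the scalar product in $L_2$ by $(\cdot,\cdot)$, and the Sobolev space $W_2^1$ by $W^1$. Let
\[
V(G)=\{v\in W^1(\R^3)^3:\ \nabla\cdot v=0,\ \ v=0\mbox{ outside }G\}.
\]
The solenoidal fields from $C_0^\infty(G)^3$ are dense in $V(G)$. For bounded $G$, see \cite[Chapter III]{galdi}. The
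unbounded case follows by cutting off and correcting the divergence with Bogovski\u\i's operator. Let $H(G)$ be the closure
of $V(G)$ in $L_2$, let $P$ be the orthogonal projection onto $H(G)$, and let $A$ be the self-adjoint operator in $H(G)$ generated by the
form $(\nabla v,\nabla\phi)$ on $V(G)$. In the rest of this section, the constants $c$ depend only on $\D$.

\begin{Le} \label{l2}
There is a number $q_0>3$ such that $\|\nabla v\|_{q_0}\le c\,(\|v\|_2+\|Av\|_2)$ for all $v$ in the domain of $A$. Furthermore,
\begin{equation} \label{bs}
\|\nabla v\|_3\le c\,\|\nabla v\|_2^{1/2}\,\|Av\|_2^{1/2}.
\end{equation}
\end{Le}

P r o o f.
For $G=\D$, Tolksdorf \cite[Corollary 1.2]{tol-18} proved that
$\|\nabla e^{-tA}f\|_q\le c\,t^{3/(2q)-5/4}\|f\|_2$ for $f\in H(\D)$, $t>0$ and $2\le q\le q_0$, with some $q_0\in(3,6)$. Hence
\begin{equation} \label{res}
\|\nabla(\mu+A)^{-1}Pf\|_q\le c\,\mu^{1/4-3/(2q)}\,\|f\|_2\quad\mbox{for }\mu>0,\ f\in L_2(\R^3)^3.
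\end{equation}
This estimate is invariant under dilations. If $G_k\to G$, then the functions $(\mu+A_k)^{-1}P_kf$ are bounded in $W^1$.
Each weak limit lies in $V(G)$ and satisfies the variational equation for solenoidal test functions from $C_0^\infty(G)^3$.
Thus it equals $(\mu+A)^{-1}Pf$, and (\ref{res}) holds for limit domains. This gives the first assertion.
If $v_j$ is the spectral component of $v$ for the interval $[2^j,2^{j+1})$, then (\ref{res}) yields
\[
\|\nabla v_j\|_3\le c\,2^{3j/4}\|v_j\|_2\le c\,\min\big(2^{j/4}\|\nabla v\|_2\,,\ 2^{-j/4}\|Av\|_2\big).
\]
Summation over all integers $j$ gives (\ref{bs}). \hfill $\Box$

\subsection{Weak and strong solutions}

A {\em weak solution} is a real, weakly continuous $H(G)$-valued function $u$ on a time interval, locally square integrable with
values in $V(G)$, such that
\begin{equation} \label{weak}
\partial_t(u,\phi)+(\nabla u,\nabla\phi)=(u\otimes u,\nabla\phi)\quad\mbox{for all }\phi\in V(G).
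\end{equation}
We call it simply a {\em solution} if $\|u\|_4^4$ is locally integrable in $t$. Since $\|u\|_4^4\le c\,\|u\|_3^2\,\|\nabla u\|_2^2$,
this is the case under the condition (\ref{L3}). For a solution, $\partial_tu$ is locally square integrable with values in
$V(G)^*$. Therefore, $u$ is continuous in $H(G)$ and satisfies the energy equality. We put $N(t)=\|\nabla u(t)\|_2^2$, and
$N(t)=\infty$ if $u(t)\notin V(G)$.

\begin{Le} \label{l3}
Let $u$ be a solution with $N(t_0)\le N_0$. Then for $t_0<t<t_0+cN_0^{-2}$, as far as it is defined, $u$ coincides with
a $V(G)$-valued function which is holomorphic in the sector $|\arg(t-t_0)|<\pi/4$, $0<|t-t_0|<cN_0^{-2}$. In this sector, it satisfies
{\em (\ref{weak})} and the estimates $N(t)\le 2N_0$, $\|u(t)\|_2\le 2\|u(t_0)\|_2$. On the real interval, $\|Au\|_2$ is
square integrable, $N$ is continuous up to $t_0$, and
\begin{equation} \label{ens}
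N'\le c\,\|u\|_4^4\,N^2.
\end{equation}
\end{Le}

P r o o f.
We follow \cite{ft-79}. By (\ref{bs}) and the inequalities $\|u\|_6\le c\|\nabla u\|_2$,
$\|u\|_6\le c\|u\|_4^{2/3}\|\nabla u\|_3^{1/3}$,
\[
\big|\big((u\cdot\nabla)u,Au\big)\big|\le c\,\min\Big(N^{3/4}\|Au\|_2^{3/2},\ \|u\|_4^{2/3}N^{1/3}\|Au\|_2^{5/3}\Big).
\]
Moreover, $|((u\cdot\nabla)u,u)|\le cN^{1/2}\|u\|_2^{1/2}\|\nabla u\|_2^{3/2}$ for complex fields. Project the equation onto the
spectral subspace of $A$ for $[0,n]$ and solve it for complex $t$. Along each ray of the sector, the derivatives
with respect to $|t-t_0|$ satisfy
\[
N'+\|Au\|_2^2\le cN^3,\qquad (\|u\|_2^2)'\le cN^2\|u\|_2^2.
\]
Letting $n\to\infty$, we obtain a holomorphic solution $\tilde u$ with the stated bounds. For real $t$, it satisfies
(\ref{ens}) by the first inequality of the proof. The difference $w=u-\tilde u$ satisfies
$(\|w\|_2^2)'\le c\,\|\tilde u\|_6^4\,\|w\|_2^2$ and is therefore zero. \hfill $\Box$

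\section{Solutions in a cone which vanish at the final time}

In this section, $K$ is a Lipschitz cone, and $u$ is a solution in $K\times(-\infty,0)$ such that
\begin{eqnarray} \label{h1}
&& \|u(t)\|_2+|t|^{1/2}\,\|\nabla u(t)\|_2\le C\,|t|^{1/4}\quad\mbox{for }t<0, \\ \label{h2}
&& \lim_{R\to\infty}\ \sup_{t<0}\ |t|^{1/8}\,\|u(t)\|_{L_4(|x|>R|t|^{1/2})}=0.
\end{eqnarray}
The solutions $u_\lambda(x,t)=\lambda u(\lambda x,\lambda^2t)$ satisfy the same conditions uniformly in $\lambda>0$. Let
\[
S(b,T)=\{t\in{\mathbb C}:\ 0<|t|<T,\ |\arg(-t)|<b\},\qquad S(b)=S(b,\infty).
\]
By Lemma \ref{l3}, there is a number $\beta\in(0,1/5)$ such that $u$ is holomorphic in $S(5\beta)$ and satisfies (\ref{h1}) there.
The condition (\ref{h2}) then holds with the supremum over $|\arg(-t)|\le4\beta$. To see this, apply the two-constants
theorem to the $L_4(|x|>R)$-valued functions $u_\lambda(t)$ for $1/2<|t|<2$.

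\subsection{An estimate on two rays}

Let $Q=\{e^{-2}<|x|<e^2\}$, and let $V_Q$ be the space of all $\phi\in V(K)$ which vanish outside $Q$. We use two sets of notation:
\begin{itemize}
\item[] the {\em global} one, \ $\|w\|=\|w\|_{L_2(\R^3)}$, \ $\|w\|_*=\|\nabla w\|_{L_2(\R^3)}$, \ ${\cal V}=V(K)$;
\item[] the {\em local} one, \ $\|w\|=\|w\|_{L_2(Q)}$, \ $\|w\|_*=\|w\|_{W^1(Q)}$, \ ${\cal V}=V_Q$.
\end{itemize}
In both cases, $\|w\|_*$ is equivalent to $\|\nabla w\|$ on ${\cal V}$. We put $[w]_t=\|w\|+|t|^{1/2}\|w\|_*$.

We fix $\alpha_0\ge0$ and $b_0>0$ with $\alpha_0+b_0<\pi/2$. Let
\[
\nu=e^{i\alpha},\quad |\alpha|\le\alpha_0,\qquad b_0/2\le b\le b_0.
\]
In Subsections 2.1--2.3, the constants $c$ depend only on $\alpha_0$ and $b_0$. We write $t=-e^s$, where $s=\sigma+iy$ lies in the strip
$\Pi=\{|y|\le b\}$. For $\Lambda\ge0$, let $\mu=1+\Lambda e^{\sigma/2}$, and let $X_\Lambda$ be the space of functions $W(s)$ with finite norm
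\[
\|W\|_{X_\Lambda}=\Big(\int_\Pi\big(\|\partial_\sigma W\|^2+\|\partial_yW\|^2\big)\,d\sigma\,dy
 +\int_{\partial\Pi}\big(\mu\,\|W\|^2+e^\sigma\|W\|_*^2\big)\,d\sigma\Big)^{1/2}.
\]
Let $Y_\Lambda$ be the space of continuous antilinear functionals on the ${\cal V}$-valued elements $\Phi$ of $X_\Lambda$. A family
of functionals $f(s)$ on ${\cal V}$ acts by $\int_{\partial\Pi}f(s)\big(\Phi(s)\big)\,d\sigma$. The elements of $X_\Lambda$ have
traces in $W_2^{1/2}(\R;L_2)$ on both lines. Hence, for every bounded sesquilinear form $\fm$ on $L_2$,
\begin{equation} \label{mass}
\|\partial_\sigma\fm(W,\cdot)\|_{Y_\Lambda}\le c\,\|\fm\|\,\|W\|_{X_\Lambda}.
\end{equation}
The spaces $X^1_\Lambda$ and $Y^1_\Lambda$ are obtained by adding to the norm of a function that of its $\sigma$-derivative.
Note that $[W(s)]_t\le c\,\|W\|_{X_\Lambda^1}$ on $\partial\Pi$, and that
\begin{equation} \label{lad}
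\|w\|_4\le c\,\|w\|^{1/4}\|w\|_*^{3/4}\le c\,e^{-3\sigma/8}\mu^{-1/8}\big(\mu^{1/2}\|w\|+e^{\sigma/2}\|w\|_*\big).
\end{equation}
We consider on $\partial\Pi$ the operator
\[
LW=(\partial_\sigma+\psi)(W,\cdot)-\nu e^s(\nabla W,\nabla\,\cdot),\qquad
\psi=\nu\Big(\frac1{4\cos\alpha}+\frac\Lambda2\,e^{s/2}\Big)+\tilde\psi(s).
\]
It arises from the Stokes system with viscosity $\nu$ after multiplication by a weight with logarithmic derivative $-\psi$.
Let $\bar\partial=(\partial_\sigma+i\partial_y)/2$.

\begin{Le} \label{l4}
There is a number $\varepsilon_0=\varepsilon_0(\alpha_0,b_0)>0$ such that, if $|\tilde\psi|+|\tilde\psi'|\le\varepsilon_0$, then
\[
\|W\|_{X_\Lambda}\le c\,\big(\|LW\|_{Y_\Lambda}+\|\bar\partial W\|_{L_2(\Pi;L_2)}\big)
\]
for all ${\cal V}$-valued $W\in X_\Lambda$. If $W\in X^1_\Lambda$, the same holds for the spaces $X_\Lambda^1$, $Y_\Lambda^1$,
with the norm of $\partial_\sigma\bar\partial W$ added on the right. The constant $c$ is independent of $\Lambda$.
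\end{Le}

P r o o f.
Testing $LW$ with $W$ on the line $y=\pm b$, we get the numbers
\[
I_\pm=iJ(\pm b)+\int\psi\,\|W\|^2d\sigma-\nu e^{\pm ib}\int e^\sigma\|\nabla W\|^2d\sigma,
\quad\mbox{where } J(y)=\im\int(\partial_\sigma W,W)\,d\sigma.
\]
For smooth $W$, we have $J'(y)=2\im\int(\partial_\sigma W,\partial_yW)\,d\sigma$. Therefore, by density,
\[
J(-b)-J(b)=\int_\Pi\big(\|\partial_\sigma W\|^2+\|\partial_yW\|^2-4\|\bar\partial W\|^2\big)\,d\sigma\,dy.
\]
We form the combination
\[
I=\frac{\im\big(e^{-i(\alpha-3b/4)}I_-\big)}{\cos(\alpha-3b/4)}-\frac{\im\big(e^{-i(\alpha+3b/4)}I_+\big)}{\cos(\alpha+3b/4)}\,.
\]
The terms with $J$ contribute $J(-b)-J(b)$. Apart from $\tilde\psi$, the other terms of $I_\pm$ are nonnegative multiples of $\nu$,
$\nu e^{\pm ib/2}$ and $-\nu e^{\pm ib}$. In $I$, these three factors are replaced by $\sin\frac{3b}4$, $\sin\frac b4$ and $\sin\frac b4$,
divided by $\cos(\alpha\pm3b/4)$. All of them are positive. Hence, for small $\varepsilon_0$,
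\[
\|W\|^2_{X_\Lambda}\le c\,\big(I+4\|\bar\partial W\|^2_{L_2(\Pi;L_2)}\big).
\]
On the other hand, $I=\im\,(LW)(\varphi W)$ with an affine function $\varphi(y)$, and so $|I|\le c\,\|LW\|_{Y_\Lambda}\|W\|_{X_\Lambda}$.
This proves the first estimate. For the second one, apply the first to $\partial_\sigma W$. Since $|\psi'|\le c\mu$, the commutator
of $L$ and $\partial_\sigma$ has norm at most $c$ from $X_\Lambda$ into $Y_\Lambda$. \hfill $\Box$

\subsection{Decay of the solution away from the vertex}

We first improve (\ref{h1}) in the shell $Q$. As in \cite[Corollary 1.1]{kr-16}, a small power weight is treated as a perturbation.

\begin{Le} \label{l5}
There exist $\varepsilon_1>0$ and $C$ such that, in the local notation,
\[
[u_\lambda(t)]_t\le C\,|t|^{1/4}\min(1,|t|)^{\varepsilon_1}\quad\mbox{for all }t\in S(3\beta),\ \lambda>0.
\]
\end{Le}

P r o o f.
For $|t|\ge1$, this follows from (\ref{h1}) and Sobolev's inequality. For the rest of the proof, we use the global notation and write $u$ for $u_\lambda$.
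Let $\varrho=(|x|/(1+|x|))^\gamma$ with small $\gamma>0$. Then $|x|\,|\nabla\varrho|+|x|^2|\nabla^2\varrho|\le c\gamma\varrho$. For $\phi\in V(K)$, put
\[
{\cal B}\phi(x)=x\int_0^1r^2\,(\phi\cdot\nabla\varrho)(rx)\,dr,\qquad {\cal E}\phi=\varrho\phi-{\cal B}\phi.
\]
The field ${\cal B}\phi$ vanishes outside $K$, and $\nabla\cdot{\cal B}\phi=\phi\cdot\nabla\varrho$. Furthermore,
\[
|{\cal B}\phi(x)|\le c\gamma\int_0^1r\,|\varrho\phi|(rx)\,dr,\qquad
|\nabla{\cal B}\phi(x)|\le c\gamma\int_0^1r^2\Big(\frac{\varrho|\phi|}{|\cdot|}+\varrho|\nabla\phi|\Big)(rx)\,dr.
\]
Using the inequalities of Minkowski and Hardy and the fact that $\varrho(rx)\le\varrho(x)$, we get
\begin{eqnarray*}
&&\|{\cal B}\phi\|\le c\gamma\|\varrho\phi\|,\qquad \|\nabla{\cal B}\phi\|\le c\gamma\|\nabla(\varrho\phi)\|,\\
&&\|\varrho^{-1}{\cal B}\phi\|\le c\gamma\|\phi\|,\qquad \|\varrho^{-1}\nabla{\cal B}\phi\|\le c\gamma\|\nabla\phi\|.
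\end{eqnarray*}
Consequently, ${\cal E}\phi\in V(K)$ and
\begin{eqnarray} \nonumber
&&|(u,{\cal E}\phi)-({\cal E}u,\phi)|\le c\gamma\,\|\varrho u\|\,\|\phi\|,\\ \label{comm}
&&|(\nabla u,\nabla{\cal E}\phi)-(\nabla{\cal E}u,\nabla\phi)|\le c\gamma\,\|\nabla(\varrho u)\|\,\|\nabla\phi\|,\\ \nonumber
&&|(u\otimes u,\nabla{\cal E}\phi)|\le c\,\|\varrho u\otimes u\|\,\|\nabla\phi\|.
\end{eqnarray}
Let $g=e^{-s/4+\varepsilon s}(\delta+e^s)^{-2\varepsilon}$, where $\delta>0$ and $\varepsilon=\min(\gamma/4,\varepsilon_0/5)$. We take
$\alpha_0=0$, $b=b_0=4\beta$, $\Lambda=0$ and $\psi=-g'/g$. By (\ref{h1}), the holomorphic function $W=g\varrho u$ belongs to $X_0$, and
$\|W-g{\cal E}u\|_{X_0}\le c\gamma\|W\|_{X_0}$. We insert ${\cal E}\phi$ into (\ref{weak}) and apply Lemma \ref{l4} to $g{\cal E}u$.
By (\ref{mass}) and (\ref{comm}),
\[
\|W\|_{X_0}\le c\gamma\,\|W\|_{X_0}+c\,\|e^{\sigma/2}\,W\otimes u\|_{L_2(\partial\Pi;L_2)}.
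\]
Fix $\gamma$ such that $c\gamma<1/4$. By (\ref{h2}) and (\ref{lad}), the region $|x|>R|t|^{1/2}$ contributes at most $\|W\|_{X_0}/4$ to the last
term if $R$ is large. In the complementary region, (\ref{h1}) shows that the $L_2$-norm of $e^{\sigma/2}W\otimes u$ is at most
$Ce^{-\varepsilon\sigma}\min(1,Re^{\sigma/2})^\gamma$, which is square integrable in $\sigma$. Thus, $\|W\|_{X_0}\le C$ uniformly in
$\delta$ and $\lambda$. Cauchy's formula, applied to $W$ and $e^{s/2}\nabla W$, gives $[W]_t\le C$ for $|y|\le3\beta$.
Letting $\delta\to0$, we obtain the assertion with $\varepsilon_1=\varepsilon$. \hfill $\Box$

\subsection{Analyticity with respect to the radius}

From now on, we use the local notation. By a {\em $\nu$-solution} on an open subset of the $t$-plane, we mean a holomorphic
$W^1(Q)$-valued function $v$ which is solenoidal, vanishes outside $K$ and satisfies
\begin{equation} \label{nu}
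\partial_t(v,\phi)+\nu\,(\nabla v,\nabla\phi)=(v\otimes v,\nabla\phi)\quad\mbox{for all }\phi\in V_Q.
\end{equation}
We write $v^z(t)$ for the function $\omega\mapsto v(e^z\omega,t)$ on the unit sphere $S^2$, and we put
\[
\langle f\rangle_t=\|f\|_{L_2(S^2)}+|t|^{1/2}\|f\|_{W^1(S^2)},\qquad
\langle v(t)\rangle_{l,\delta}=\sup_{|\re z|<l,\ |\im z|<\delta}\langle v^z(t)\rangle_t.
\]
A bound for the last quantity includes the assertion that $v^z(t)$ extends holomorphically to this rectangle.

Fix a real function $\chi\in C_0^\infty(e^{-2},e^2)$ equal to one on $[e^{-1},e]$. For small real $\theta$, the mapping
$\Psi(x)=e^{\theta\chi(|x|)}x$ is a diffeomorphism which preserves $Q$ and $K$. Its Piola transformation $w\mapsto\hat w$ is defined by
\[
\hat w\circ\Psi=(\det\Psi')^{-1}\,\Psi'\,w.
\]
Since $\nabla\cdot w=\det\Psi'\ (\nabla\cdot\hat w)\circ\Psi$, it maps $V_Q$ onto itself. For a $\nu$-solution $v$, let $w(\theta)$ be the
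field whose transform is $v$. Then
\begin{equation} \label{def}
\partial_t\fm(w,\phi)+\nu\,\fa(w,\phi)=\fb(w,w,\phi)\quad\mbox{for all }\phi\in V_Q,
\end{equation}
where $\fm(w,\phi)=(\hat w,\hat\phi)$, $\fa(w,\phi)=(\nabla\hat w,\nabla\hat\phi)$ and
$\fb(w_1,w_2,\phi)=(\hat w_1\otimes\hat w_2,\nabla\hat\phi)$. After a change of variables, these forms are integrals over $Q$ with
coefficients which are smooth in $x$ and holomorphic in $\theta$ in a fixed disc about zero.

Since differentiability of $w$ in $\theta$ is not known in advance, we work with divided differences. Let $\theta_0,\ldots,\theta_n$ be distinct
nodes in a small interval $[-\vartheta,\vartheta]$. Let $w_{kl}=w[\theta_k,\ldots,\theta_l]$ be the divided differences of $w$, and let
$\fm_k$, $\fa_k$, $\fb_k$ be those of the forms with nodes $\theta_0,\ldots,\theta_k$. As forms on $L_2\times L_2$, $W^1\times W^1$ and
$L_4\times L_4\times W^1$, respectively, the latter have norms at most $R_0^{k+1}$ with an absolute constant $R_0\ge1$. By the Leibniz rule,
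(\ref{def}) implies
\begin{equation} \label{leib}
\sum_{k=0}^n\big(\partial_t\fm_k(w_{kn},\phi)+\nu\,\fa_k(w_{kn},\phi)\big)=\sum_{0\le k\le l\le n}\fb_k(w_{kl},w_{ln},\phi).
\end{equation}
Since $w(\theta)=v$ near $\partial Q$, we have $w_{0n}\in V_Q$ for $n\ge1$. This is why a local estimate is possible in spite of the pressure.

We need the following two relations, valid for $|t|\le1$.
\begin{itemize}
\item[(a)] If $\langle v(t)\rangle_{3,\delta}\le a$ and $\vartheta\le\vartheta(\delta)$, then $[w_{kl}]_t\le a\,C(\delta)^{l-k+1}$.
\item[(b)] If $[w_{0n}]_t\le a\rho^{-n}$ for all $n\ge0$ and all nodes in $[-\vartheta,\vartheta]$, where $\rho\le1$, then
$\langle v(t)\rangle_{1,\rho/2}\le C(\rho)\,a$.
\end{itemize}
In the case (a), $w(\theta)$ is holomorphic and bounded in a disc, and Cauchy's formula applies. In the case (b), $w$ is infinitely
differentiable near $\theta=0$, and $[\partial_\theta^nw(0)]_t\le a\,n!\,\rho^{-n}$. Since $w(\theta)=e^{2\theta}v(e^\theta x)$ for
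$e^{-1}<|x|<e$, the function $\langle\partial_z^n(e^{2z}v^z)\rangle_t$ has norm at most $c\,a\,n!\,\rho^{-n}$ in $L_2(-1,1)$. The
one-dimensional Sobolev inequality and Taylor's formula then give (b).

The important point in the next lemma is that $\rho$ does not depend on the width $\delta$ which is known beforehand.

\begin{Le} \label{l6}
There is a number $\rho=\rho(\alpha_0,b_0)>0$ with the following property. Let $b_1>b$ and $0<\varepsilon<\min(\varepsilon_1,\varepsilon_0/2)$.
Let $v$ be a $\nu$-solution on $S(b_1,T)$ which satisfies there one of the conditions
\begin{itemize}
\item[{\em (i)}] $T=\infty$ and $[v(t)]_t\le C_1|t|^{1/4}\min(1,|t|)^{\varepsilon_1}$,
\item[{\em (ii)}] $T\le1$ and $\langle v(t)\rangle_{3,\delta}\le C_1|t|^{1/4+\varepsilon_1}$ with some $\delta>0$.
\end{itemize}
Then $\langle v(t)\rangle_{1,\rho}\le C_2|t|^{1/4+\varepsilon}$ on $S(b,T')$. Here, $C_2$ and $T'>0$ depend on the constants in the
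assumptions, but not on $v$.
\end{Le}

P r o o f.
1) In both cases, $[w(\theta)]_t+[\partial_sw(\theta)]_t+[\partial_s^2w(\theta)]_t\le Ce^{\sigma/4}\min(1,e^\sigma)^{\varepsilon_1}$
for $s\in\Pi$, $e^\sigma\le T/2$, by Cauchy's estimates. In the case (i), let $\eta=1$. In the case (ii), let $\eta(\sigma)$ be a smooth function
equal to one for $e^\sigma\le T/3$ and to zero for $e^\sigma\ge T/2$. With a large number $\Lambda$, we put
\[
g=\exp\Big(-\frac{\nu s}{4\cos\alpha}\Big)\,(1+e^{-s})^\varepsilon,\qquad h=\exp\big(-\nu\Lambda e^{s/2}\big),\qquad
W_{kl}=\eta\,g\,h^{l-k}\,w_{kl}.
\]
In $\Pi$, the modulus of $g$ is comparable to $e^{-\sigma/4}\min(1,e^\sigma)^{-\varepsilon}$, and $|h|\le\exp(-c\Lambda e^{\sigma/2})$. The function
$\psi_n=-(gh^n)'/(gh^n)$ has the form required in Lemma \ref{l4}, with $n\Lambda$ in place of $\Lambda$ and $\tilde\psi=\varepsilon/(1+e^s)$.
We write ${\cal X}_n=X^1_{n\Lambda}$ and ${\cal Y}_n=Y^1_{n\Lambda}$. For $n\ge1$, we have $W_{0n}\in{\cal X}_n$, because $w_{0n}$ is a
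linear combination of the $w(\theta_j)$. Multiplying (\ref{leib}) by $-e^s\eta gh^n$, we get
\begin{eqnarray} \label{main}
&&\sum_{k=0}^n\Big((\partial_\sigma+\psi_n)\,\fm_k(h^kW_{kn},\cdot)-\nu e^s\,\fa_k(h^kW_{kn},\cdot)\Big)\nonumber\\
&&\qquad=\eta'gh^n\sum_{k=0}^n\fm_k(w_{kn},\cdot)-e^s\eta gh^n\sum_{0\le k\le l\le n}\fb_k(w_{kl},w_{ln},\cdot).
\end{eqnarray}

2) Let $d>0$ be small. We put $a_0=d$ and $a_n=\sup\|W_{0n}\|_{{\cal X}_n}$ for $n\ge1$, the supremum being taken over all nodes.
We estimate the terms of (\ref{main}) in ${\cal Y}_n$, assuming that $\Lambda$ is sufficiently large depending on $d$ and on the
constants in the assumptions.

{\em Linear terms.} Let $\xi=k\Lambda e^{\sigma/2}$. The function $h^k$ and its first two derivatives are bounded by $c(1+\xi)^2e^{-c\xi}$. Passing
from ${\cal X}_j$ to ${\cal X}_{j+k}$ multiplies the weight $\mu$ by at most $1+\xi$. Hence, uniformly in $j$ and $k$,
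\[
\|h^kW\|_{{\cal X}_{j+k}}\le c\,\|W\|_{{\cal X}_j}.
\]
For the same reason, we have for all $n\ge1$
\[
\|h^nW_{nn}\|^2_{{\cal X}_n}\le C\int_{\R}\min(1,e^\sigma)^{2(\varepsilon_1-\varepsilon)}\exp(-c\Lambda e^{\sigma/2})\,d\sigma\le d^2.
\]
By (\ref{mass}), a term with $k\ge1$ on the left of (\ref{main}) has norm at most $cR_0^ka_{n-k}$. The term with $k=0$ differs from $LW_{0n}$
by at most $c\vartheta\|W_{0n}\|_{{\cal X}_n}$.

{\em Quadratic terms.} For $k<l<n$, we write $\eta=\eta^2+\eta(1-\eta)$. The first part gives
$e^sg^{-1}h^k\fb_k(W_{kl},W_{ln},\cdot)$. By (\ref{lad}) with $\mu=1$,
\[
e^{\sigma/2}|g|^{-1}\,\|W\|_4\,\|\tilde W\|_4\le c\,[W]_t\,[\tilde W]_t.
\]
We estimate an undifferentiated factor in $L_\infty(\partial\Pi)$ and the other factor in $L_2(\partial\Pi)$. This gives the bound
$cR_0^ka_{l-k}a_{n-l}$. If $l=k$ or $l=n$, then the term has the two arguments $w(\theta_l)$ and $h^kW_{kn}$. We apply (\ref{lad}) with $\mu=1$ to the
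first one and with $\mu=1+n\Lambda e^{\sigma/2}$ to the second one. The norm of the term is then at most
\[
CR_0^k\,\sup_\sigma\frac{\min(1,e^\sigma)^{\varepsilon_1}}{(1+\Lambda e^{\sigma/2})^{1/8}}\ \|h^kW_{kn}\|_{{\cal X}_n}
 \le d\,R_0^k\,\|h^kW_{kn}\|_{{\cal X}_n}.
\]

{\em Cut-off terms.} In the case (ii), there remain the terms with $\eta'$ or $\eta(1-\eta)$, and the function
$\bar\partial W_{0n}=\eta'gh^nw_{0n}/2$. They are supported in $T/3\le|t|\le T/2$. By (a), the sum of their norms is at most
$C^n(1+n\Lambda)\exp(-cn\Lambda T^{1/2})\le d$.

3) We apply Lemma \ref{l4} to $W_{0n}$. For small $\vartheta$ and $d$, the terms containing $W_{0n}$ itself can be absorbed. This gives
\begin{equation} \label{rec}
a_n\le c\sum_{k=1}^nR_0^k\,a_{n-k}+c\sum_{\substack{k+i+j=n\\ i,j<n}}R_0^k\,a_i\,a_j\qquad(n\ge1).
\end{equation}
Choose $\rho_1>0$ such that $R_0\rho_1\le1/2$ and $cR_0\rho_1\le1/8$. It depends only on $\alpha_0$ and $b_0$. The sums
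$\Sigma_n=\sum_{j\le n}a_j\rho_1^j$ satisfy
\[
\Sigma_n\le d+\tfrac14\,\Sigma_{n-1}+2c\,\Sigma_{n-1}^2.
\]
If $16cd\le1$, it follows by induction that $\Sigma_n\le2d$. Thus, $a_n\le2d\rho_1^{-n}$.

Consequently, $[gh^nw_{0n}]_t\le C\rho_1^{-n}$ on the part of $\partial\Pi$ where $e^\sigma\le T/3$. In the case (ii), the same holds on the
segment $e^\sigma=T/3$ by (a) and the choice of $\Lambda$. The functions $gh^nw_{0n}$ and $e^{s/2}gh^nw_{0n}$ are bounded and holomorphic with values in $L_2(Q)$ and
$W^1(Q)$, respectively. By the maximum principle, the estimate extends to the interior. For $|t|<T'=\min(T/3,\Lambda^{-2})$, we have $|h|\ge1/e$,
and therefore $[w_{0n}]_t\le C|t|^{1/4+\varepsilon}(e/\rho_1)^n$. For $n=0$, this holds by assumption. Now (b) gives the result with
$\rho=\rho_1/(2e)$. \hfill $\Box$ \\

We also need to transport analyticity forward along a segment.

\begin{Le} \label{l7}
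For given $\alpha_0<\pi/2$, $l_0\ge1$ and $\delta>0$, there are positive numbers $\rho$, $d_0$, $C_2$ with the following property. Let $v$ be a
$\nu$-solution near a segment $t=t_1+\tau\sigma$, $0\le\sigma\le l$, where $\tau>0$, $1\le l\le l_0$ and $\tau/2\le|t|\le l_0\tau\le1$. Suppose that
\begin{eqnarray*}
&& [v(t)]_t+\tau\,[\partial_tv(t)]_t\le d\,\tau^{1/4}\quad\mbox{for }0\le\sigma\le l,\\
&& \langle v(t)\rangle_{3,\delta}+\tau\,\langle\partial_tv(t)\rangle_{3,\delta}\le d\,\tau^{1/4}\quad\mbox{for }0\le\sigma\le1,
\end{eqnarray*}
where $d\le d_0$. Then $\langle v(t)\rangle_{1,\rho}\le C_2\,d\,\tau^{1/4}$ on the whole segment.
\end{Le}

P r o o f.
In this proof, the constants depend on $\alpha_0$, $l_0$ and $\delta$. Let $X$ be the space of functions of $\sigma\in\R$ with the norm
\[
\|W\|_{W_2^{1/2}(\R;L_2(Q))}+\tau^{1/2}\,\|W\|_{L_2(\R;W^1(Q))}.
\]
We define $Y$, $X^1$, $Y^1$ from $X$ as before and put $LW=(\partial_\sigma+1)(W,\cdot)+\nu\tau(\nabla W,\nabla\,\cdot)$.
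Let $A_Q$ be the self-adjoint operator generated by the Dirichlet form on $V_Q$. We have
$|i\xi+1+\nu\mu|\ge c\,(|\xi|+1+\mu)$ for real $\xi$ and $\mu\ge0$. By the Fourier transform and the spectral theorem, $L$ is an isomorphism
from the $V_Q$-valued part of $X^1$ onto $Y^1$, uniformly in $\tau$. Its inverse is the convolution with $e^{-\sigma(1+\nu\tau A_Q)}$, $\sigma>0$, and so
the values of $W$ for $\sigma<l$ depend only on those of $LW$ for $\sigma<l$. Hence the estimate $\|W\|_{X^1}\le C\|LW\|_{Y^1}$ also holds for the restrictions
to $(-\infty,l)$, with the quotient norms. We use these norms below.

Let $\eta$ be smooth, $\eta=0$ for $\sigma\le0$ and $\eta=1$ for $\sigma\ge1$. Put $g=\tau^{-1/4}e^{-\sigma}$, $W_{kj}=\eta gw_{kj}$,
$a_0=Cd$ and $a_n=\sup\|W_{0n}\|_{X^1}$. We multiply (\ref{leib}) by $\tau\eta g$ and argue as in the previous proof, with $h=1$.
The linear terms are bounded as there. For the quadratic terms, we use the inequality
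$\tau^{3/4}\|W\|_4\|\tilde W\|_4\le C[W]_t[\tilde W]_t$. By the first assumption, each factor $gw(\theta_j)$ contributes at most $Cd$. The cut-off
terms are supported in $[0,1]$. By the second assumption and (a), their norms are at most $R_0^na_0$, if $R_0$ is enlarged depending on $\delta$.
Thus, (\ref{rec}) holds again, and $a_n\le2a_0\rho_1^{-n}$ for small $d_0$. This gives $[w_{0n}]_t\le Cd\tau^{1/4}\rho_1^{-n}$ for
$1\le\sigma\le l$. The result follows from (b), with $\rho=\min(\rho_1/2,\delta)$. \hfill $\Box$

\subsection{Continuation beyond the angle \boldmath $\pi/4$}

We return to the solution $u$ and put $\kappa_1=\pi/4+\beta/4$.

\begin{Le} \label{l8}
For every $t<0$, the $W^1(S^2)$-valued function $z\mapsto u^z(t)$ has a bounded holomorphic extension to a half-strip
$\re z>z_0$, $|\im z|<\kappa_1+\delta$ with $\delta>0$.
\end{Le}

P r o o f.
Let ${\cal O}$ be an open subset of $S(3\beta,1)$. We say that the angle $\kappa\ge0$ is {\em reached on} ${\cal O}$ if there are
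$\delta,\varepsilon,C>0$ such that, for every $\lambda>0$, the function $u_\lambda^z(t)$ extends holomorphically to
\[
|\re z|<3,\quad-\delta<\im z<\kappa+\delta,\quad t\in{\cal O}
\]
and satisfies $\langle u_\lambda^z(t)\rangle_t\le C|t|^{1/4+\varepsilon}$ there. In this case, and also for $\kappa=0$, the function
\begin{equation} \label{rot}
v(x,t)=e^{i(\beta-\kappa)}\,u_\lambda(e^{i\kappa}x,e^{i\beta}t)
\end{equation}
is a $\nu$-solution on $e^{-i\beta}{\cal O}$ with $\nu=e^{i(\beta-2\kappa)}$. Indeed, for real $\zeta$ the field $U=u_\lambda(e^\zeta x,t)$ is solenoidal,
vanishes outside $K$ and satisfies
\[
\partial_t(U,\phi)+e^{-2\zeta}(\nabla U,\nabla\phi)=e^{-\zeta}(U\otimes U,\nabla\phi)\quad\mbox{for }\phi\in V_Q,
\]
and these properties persist under analytic continuation in $\zeta$. For $0\le\kappa\le\kappa_1$, we have $|\arg\nu|\le\alpha_0=\pi/2-\beta/2$.
We put $b_0=\beta/4$.

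Lemmas \ref{l6} and \ref{l7} give extensions for $|\re z|<1$. These are holomorphic in $t$ too, since they are locally bounded and
holomorphic in $t$ for real $z$. The identity $u_\lambda^{z+j}(t)=e^{-j}u^z_{\lambda e^j}(e^{-2j}t)$, $|j|\le2$, then gives extensions for $|\re z|<3$,
at the cost of decreasing the number $T$ below.

1) We apply Lemma \ref{l6} to (\ref{rot}), first for $\kappa=0$, where the condition (i) holds by Lemma \ref{l5}. It shows that the angle
$\rho/2$ is reached on $e^{i\beta}S(b_0,T)$ for some $T>0$. If an angle $\kappa\le\kappa_1$ is reached on $e^{i\beta}S(b_1,T)$, where $b_0/2<b_1\le b_0$, then (\ref{rot})
satisfies (ii). Hence $\kappa+\rho/2$ is reached on $e^{i\beta}S(b,T')$ for any $b\in(b_0/2,b_1)$. The number $\rho$ is the same in each step.
After finitely many steps, $\kappa_1$ is reached on a sector ${\cal O}_1=e^{i\beta}S(b_0/2,T_1)$, with some $\delta=\delta_1$.

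2) It remains to pass to real $t$. For $0<r\le1/4$, consider the rectangle
\[
{\cal R}_r=\{-1+\zeta e^{i\beta}:\ -l-r<\re\zeta<r,\ |\im\zeta|<r\}
\]
and the set ${\cal O}(r,T)=\bigcup_{0<\tau<T}\tau{\cal R}_r$. For small $r$ and $T$, this set lies in $S(2\beta,1)$. Fix $l$ so large that
$|\arg(-t)-\beta|<b_0/4$ on the part of ${\cal R}_{1/4}$ where $\re\zeta<2-l$.

Suppose that $\kappa=0$, or that $\kappa\le\kappa_1$ is reached on ${\cal O}(r,T)$. Let $r'<r$. We apply Lemma \ref{l7} to (\ref{rot}) on the
horizontal segments which fill $e^{-i\beta}\tau{\cal R}_{r'}$, with $l_0=l+2$ and $\delta=\delta_1$. By Cauchy's estimates, its first assumption holds with
$d=C\tau^\varepsilon$ for some $\varepsilon>0$. The second one holds by step 1, because the initial parts of the segments lie in $e^{-i\beta}{\cal O}_1$.
For small $\tau$, we have $d\le d_0$. Hence $\kappa+\rho/2$ is reached on ${\cal O}(r',T')$, where $\rho$ depends only on $\alpha_0$, $l$ and $\delta_1$.
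After finitely many steps, $\kappa_1$ is reached on a set containing a real interval $(-T,0)$.

3) Fix $t<0$. For large $\lambda$, the function $u^{z+\log\lambda}(t)=\lambda^{-1}u_\lambda^z(t/\lambda^2)$ is holomorphic for $|\re z|<3$,
$-\delta<\im z<\kappa_1+\delta$, and its $W^1(S^2)$-norm is at most $C\lambda^{-1/2}|t|^{-1/4}$. These extensions agree with one another. Since $u$ is real,
reflection in the real axis completes the proof. \hfill $\Box$

\subsection{A backward uniqueness theorem}

We use three known interior results. Here $B(x,R)$ denotes a ball.
\begin{itemize}
\item[(I)] Let $u$ solve (\ref{ns1}) weakly in $B(x,2R)\times(-1,0)$ and belong there to $L_\infty(L_2)$, $L_2(W^1)$ and $L_l(L_6)$ with some $l>4$.
Then every spatial derivative of $u$ is bounded in $B(x,R)\times(-1/2,0)$ in terms of $R$, $l$ and these norms
(\cite{serrin-62}; see also \cite[Chapter 13]{rrs-16}).
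\item[(II)] Such a solution is real analytic in $x$ (\cite{kahane-69}).
\item[(III)] Let $R>2$. Suppose that $|\xi|\le C_0$ and $|\partial_t\xi-\Delta\xi|\le C_0(|\xi|+|\nabla\xi|)$ in $B(x,R)\times(-1,0)$, and that $\xi=0$ for
$t=0$. Then $|\xi(x,t)|\le Ce^{-cR^2/|t|}$ for $-\gamma<t<0$, with positive constants $C,c,\gamma$ depending only on $C_0$. This is
\cite[Lemma 2.2]{ls-12}. It rests on the first Carleman inequality of \cite{ess-03} and holds equally for vector functions.
\end{itemize}

\begin{Th} \label{t1}
Let $K$ be an arbitrary Lipschitz cone. If a solution $u$ in $K\times(-\infty,0)$ satisfies {\em (\ref{h1})} and {\em (\ref{h2})}, then $u=0$.
\end{Th}

P r o o f.
Choose a ball $B(\omega_0,4r)\subset K\cap Q$ with $|\omega_0|=1$. By Lemma \ref{l5},
$\|u_\lambda(t)\|_{W^1(Q)}\le C|t|^{\varepsilon_1-1/4}$ for $-1<t<0$. Thus, (I) applies to $u_\lambda$ uniformly in $\lambda$. Consequently, $u$ and its
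spatial derivatives are bounded in $B(\lambda\omega_0,2\lambda r)\times(-1,0)$, uniformly for $\lambda\ge2$. The vorticity $\xi=\nabla\times u$
satisfies the equation $\partial_t\xi-\Delta\xi=(\xi\cdot\nabla)u-(u\cdot\nabla)\xi$, and it tends to zero as $t\to0$ by (\ref{h1}). By (III),
\begin{equation} \label{gauss}
|\xi(\lambda\omega,t)|\le C\,e^{-c\lambda^2/|t|}
\end{equation}
for $-\gamma<t<0$, large $\lambda$ and all $\omega$ in the cap $\Gamma=S^2\cap B(\omega_0,r)$.

Fix $t\in(-\gamma,0)$ and $\varphi\in L_2(\Gamma)^3$, and let $F(z)=\int_\Gamma\xi(e^z\omega,t)\cdot\varphi(\omega)\,d\omega$. The function
$e^z\xi(e^z\omega,t)$ is a linear expression in $\partial_zu^z$ and $\nabla_\omega u^z$ with coefficients independent of $z$. By Lemma \ref{l8}, $F$ is bounded and
holomorphic for $\re z>z_0+1$, $|\im z|<\kappa_1$. As a function of $\zeta=e^{\pi z/(2\kappa_1)}$, it is bounded and holomorphic in a right half-plane.
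By (\ref{gauss}), it is $O(\exp(-c\,\zeta^{4\kappa_1/\pi}))$ on the real axis. Since $4\kappa_1/\pi>1$, it decays faster than every exponential.
The Phragm\'en--Lindel\"of theorem gives $F=0$.

Thus, $\xi(\cdot,t)$ vanishes on an open subset of $K$, and by (II) in all of $K$. Then $u(t)\in W^1(\R^3)^3$ has zero divergence and zero curl, which means
that $u(t)=0$. Since this holds for $-\gamma<t<0$ and $u$ is analytic in $t$, the theorem follows. \hfill $\Box$

\begin{Co}
Let $K$ be a Lipschitz cone, and let $U\in V(K)$ be a real solution of Leray's system
\[
-\Delta U+\tfrac12\,\big(U+(x\cdot\nabla)U\big)+(U\cdot\nabla)U+\nabla p=0\quad\mbox{in }K.
\]
Then $U=0$.
\end{Co}

P r o o f.
The solution $u(x,t)=|t|^{-1/2}U(|t|^{-1/2}x)$ satisfies (\ref{h1}) and (\ref{h2}). \hfill $\Box$

\section{Solutions with bounded \boldmath $L_3$-norm}

\subsection{A scale-invariant energy estimate}

We consider solutions which satisfy
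\begin{equation} \label{M}
\|u(t)\|_3\le M,\qquad \|u(t)-u(t')\|_2^2+\int_{t'}^tN(\tau)\,d\tau\le M\,(t-t')^{1/2}
\end{equation}
for all $t'\le t$ in an interval. Both inequalities are invariant under the substitution $u\to u_\lambda$.

\begin{Le} \label{l9}
Let $G$ be $\D$ or a limit domain, and let $u$ be a weak solution in $G\times[0,T]$ with $\|u(0)\|_2\le M_0$ and $\|u(t)\|_3\le M_0$ for almost
all $t$. Then {\em (\ref{M})} holds on $[t_0,T]$ for every $t_0>0$, where $M$ depends only on $\D$, $M_0$ and $t_0$.
\end{Le}

P r o o f.
By continuity in $L_2$, the $L_3$-bound holds for all $t$. From (\ref{bs}), we get $\|\nabla Ae^{-\tau A}\phi\|_3\le c\tau^{-7/4}\|\phi\|_2$. Therefore,
Duhamel's formula gives
\[
\|Ae^{-\tau A}u(t)\|_2\le\frac{M_0}{t+\tau}+cM_0^2\int_0^t(t-t'+\tau)^{-7/4}dt'\le C\tau^{-3/4}\quad\mbox{for }t\ge t_0,\ \tau>0.
\]
Let $t_0\le t'<t$, $\tau=t-t'$ and $a=e^{-\tau A}u(t')$. Integrating the last estimate, we obtain $\|u(t')-a\|_2\le C\tau^{1/4}$ and
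\[
\|\nabla a\|_2\le\int_\tau^\infty\|A^{3/2}e^{-\tau'A}u(t')\|_2\,d\tau'\le C\tau^{-1/4}.
\]
By (\ref{bs}), $\|\nabla a\|_3\le C\tau^{-1/2}$. As in Calder\'on's splitting method \cite{cal-90}, we test (\ref{weak}) with $u-a$. This yields
\[
\partial_t\|u-a\|_2^2+N\le\|\nabla a\|_2^2+2M_0^2\,\|\nabla a\|_3\le C\tau^{-1/2}.
\]
It remains to integrate over $(t',t)$. \hfill $\Box$

\subsection{Limits of rescaled solutions}

From now on, $M$ is fixed, and the constants depend on $M$ and $\D$. Let $|f|_{\rm ul}=\sup_x\|f\|_{L_2(B(x,1))}$. On a unit cube, we have
$\|f\|_4^4\le\|f\|_2\|f\|_6^3$ and $\|f\|_6\le c\,(\|\nabla f\|_2+\|f\|_3)$. Summing over the cubes of a lattice which meet a given set $E$, we get
\begin{equation} \label{cube}
\|f\|^4_{L_4(E)}\le c\,\big(\|\nabla f\|_2^3+\|f\|_3^3\big)\sup_{{\rm dist}(x,E)\le1}\|f\|_{L_2(B(x,1))}.
\end{equation}

\begin{Le} \label{l10}
Suppose that a solution satisfies {\em (\ref{M})} on $[-1,0]$ and that $N(t)\ge3M$ for some $t\in[-1/2,0]$. Then $|u(t')|_{\rm ul}\ge c_0>0$ for some
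$t'\in[-1,0]$.
\end{Le}

P r o o f.
By (\ref{M}), there is a time $t_0\in[-1,-1/2]$ with $N(t_0)\le2M$. By Lemma \ref{l3}, $N$ is continuous from $t_0$ up to the first time $t_1\le0$
at which it equals $3M$. From (\ref{ens}), we get
\[
\frac1{2M}-\frac1{3M}\le c\int_{t_0}^{t_1}\|u\|_4^4\,dt.
\]
Since $N\le3M$ on this interval, the result follows from (\ref{cube}). \hfill $\Box$

\begin{Le} \label{l11}
Let $G_k$ be limit domains, or let $G_k=\lambda_k(\D-x_k)$ with $\lambda_k\to\infty$. Let $u_k$ be solutions in $G_k$ satisfying {\em (\ref{M})} on
$[-T_k,0]$, where $T_k\to\infty$ and $|u_k(0)|_{\rm ul}\to0$. Then a subsequence converges in $L_{2,{\rm loc}}(\R^3)$, locally uniformly in $t\le0$. The limit $u$
is zero or a solution in a limit domain. It satisfies {\em (\ref{M})} on $(-\infty,0]$, and $u(0)=0$.
\end{Le}

P r o o f.
By (\ref{M}), the functions $u_k$ are locally bounded and equicontinuous in $t$ with values in $L_2$ of any ball. For given $t$ and $\tau$, there is a time
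$t'\in[t-\tau,t]$ with $N_k(t')\le M\tau^{-1/2}$, and $\|u_k(t)-u_k(t')\|_2^2\le M\tau^{1/2}$. By Rellich's theorem, the sequence $u_k(t)$ is therefore
precompact in $L_{2,{\rm loc}}$. We apply the Arzel\`a--Ascoli theorem and assume also that $G_k\to G$. The limit vanishes outside $G$ and satisfies
(\ref{M}) and $u(0)=0$. In particular, $\|u(t)\|_2^2\le M|t|^{1/2}$, so that $u(t)\in V(G)$ for almost all $t$. We can pass to the limit in (\ref{weak}) for solenoidal
$\phi\in C_0^\infty(G)^3$, and these are dense in $V(G)$. \hfill $\Box$

\begin{Le} \label{l12}
Let $u_k$ be solutions in $\D$ or in limit domains which satisfy {\em (\ref{M})} on intervals $[t_k-\tau_0,t_k]$ of fixed length. Suppose that
$N_k(t_k)\to\infty$. Then there are $r_k\to0$ and $x_k\in\R^3$ such that a subsequence of the functions
\[
r_k\,u_k(x_k+r_kx,\ t_k+r_k^2t)
\]
converges, in the sense of Lemma {\em \ref{l11}}, to a nonzero solution $v$ with $v(0)=0$.
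\end{Le}

P r o o f.
Choose integers $n=n_k\to\infty$ with $n^{2n+1}\le N_k(t_k)$. On one of the sets $\{n^{2j-1}\le|u_k(t_k)|<n^{2j+1}\}$, $j=1,\ldots,n$, the integral of
$|u_k(t_k)|^3$ is at most $M^3/n$. With this $j$, let $r_k=n^{-2j}$ and $f(x)=r_ku_k(r_kx,t_k)$. Then
\[
\int_{1/n\le|f|<n}|f|^3dx\le\frac{M^3}n,\qquad\int_{|f|\ge n}|f|^2dx\le\frac{M^3}n,
\]
and hence $|f|_{\rm ul}\to0$. On the other hand, $\|\nabla f\|_2^2=r_kN_k(t_k)\ge n$. By Lemma \ref{l10}, we can choose $x_k$ such that the rescaled solution has
norm at least $c_0$ in $L_2(B(0,1))$ at some time in $[-1,0]$. Now Lemma \ref{l11} applies. \hfill $\Box$

\subsection{A solution with almost minimal norm}

Let ${\cal W}$ be the set of all solutions in limit domains which satisfy (\ref{M}) on $(-\infty,0]$ and for which $u(0)=0$, while $u(t)\not=0$ for
$t<0$. This set is invariant under dilations and spatial translations. Since the energy does not increase, the solution $v$ of Lemma \ref{l12} belongs
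to ${\cal W}$ after a shift in time.

\begin{Le} \label{l13}
There is a constant $c_1>0$ such that $|u(-1)|_{\rm ul}\ge c_1$ for all $u\in{\cal W}$.
\end{Le}

P r o o f.
For $u\in{\cal W}$, the function $N$ is unbounded near $t=0$. Otherwise, Lemma \ref{l3} would continue $u$ analytically across $t=0$. The continuation
would be zero for $t>0$, and hence also for small $t<0$.

Suppose that $u_k\in{\cal W}$ and $|u_k(-1)|_{\rm ul}\to0$. By Lemmas \ref{l10} and \ref{l11}, suitable translates of a subsequence converge to a solution which is
zero at $t=-1$ and nonzero at a later time. This contradicts the energy equality. \hfill $\Box$

\begin{Le} \label{l14}
If $\D$ is of conical type, then ${\cal W}$ is empty.
\end{Le}

P r o o f.
Assume the contrary. Let $m(u)=\sup_t\|u(t)\|_3^3$, and let $m_*$ be the infimum of $m$ on ${\cal W}$. By H\"older's inequality, there is a number $c_2>0$ such
that $\int_E|f|^3dx\ge c_2$ whenever $E$ lies in a unit ball and $\|f\|_{L_2(E)}\ge c_1/2$. By Lemma \ref{l13} and scaling,
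\begin{equation} \label{low}
\|v(t)\|_3^3\ge c_2\quad\mbox{for all }v\in{\cal W},\ t<0.
\end{equation}
We fix $u\in{\cal W}$ with $m(u)<m_*+c_2$. Let $G$ be its domain.

1) We show that $u$ satisfies (\ref{h1}). The bound for $\|u(t)\|_2$ is contained in (\ref{M}). If $|t|^{1/2}N(t)$ is unbounded, then there are dilations $u_k$
of $u$ with $N_k(-1)\to\infty$. Let $r_k$, $x_k$ and $v$ be given by Lemma \ref{l12}, and let $B_k$ be a unit ball with
$\|u_k(-1)\|_{L_2(B_k)}\ge c_1$. Fix $t<0$ and $R>0$. By (\ref{M}) and H\"older's inequality, the norm of $u_k(-1+r_k^2t)$ in
$L_2(B_k\backslash B(x_k,Rr_k))$ exceeds $c_1/2$ for large $k$. Hence
\[
\int_{B(x_k,Rr_k)}|u_k(x,-1+r_k^2t)|^3\,dx\le m(u)-c_2.
\]
By Fatou's lemma, $m(v)\le m(u)-c_2<m_*$, which is impossible.

2) By Lemma \ref{l13}, we can choose points $x(t)$ such that the norm of $u(t)$ in $L_2(B(x(t),|t|^{1/2}))$ is at least $c_1|t|^{1/4}$. We claim that
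\begin{equation} \label{tight}
\lim_{R\to\infty}\ \sup_{t<0}\ |t|^{1/8}\,\|u(t)\|_{L_4(|x-x(t)|>R|t|^{1/2})}=0.
\end{equation}
Suppose that this fails. By (\ref{h1}) and (\ref{cube}), there are dilations $u_k$ of $u$ and two sequences of unit balls, whose distance tends to
infinity, on which the $L_2$-norms of $u_k(-1)$ are bounded from below. Centering at these balls, we obtain two limits $v_1$, $v_2$ which are nonzero at
$t=-1$. They satisfy (\ref{h1}) and are therefore analytic for $t<0$. Hence they belong to ${\cal W}$. Since the balls move apart,
\[
\|v_1(t)\|_3^3+\|v_2(t)\|_3^3\le m(u)\quad\mbox{for all }t<0.
\]
By (\ref{low}), this again gives $m(v_1)\le m(u)-c_2<m_*$.

3) Let $t\le t'\le(1-d)t<0$ with a small fixed $d>0$. By (\ref{M}), the norm of $u(t')$ in $L_2(B(x(t),|t|^{1/2}))$ is at least $c_1|t|^{1/4}/2$. Its
$L_4$-norm on this ball is then at least $c|t|^{-1/8}$, and (\ref{tight}) implies $|x(t)-x(t')|\le C|t|^{1/2}$. Summing a geometric series, we find a point
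$x_*$ such that $|x(t)-x_*|\le C|t|^{1/2}$ for all $t<0$. After a translation, $x_*=0$. Then $u$ satisfies (\ref{h1}), (\ref{h2}), and there is a number $R$ such that
\[
\|u_\lambda(-1)\|_{L_2(B(0,R))}\ge c_1\quad\mbox{for all }\lambda>0.
\]

4) Since $\D$ is of conical type, the domains $\lambda_k^{-1}G$ converge to a Lipschitz cone $K$ for some sequence $\lambda_k\to\infty$. By Lemma \ref{l11},
a subsequence of $u_{\lambda_k}$ converges to a solution in $K$. This solution is nonzero and satisfies (\ref{h1}) and (\ref{h2}), in contradiction to
Theorem \ref{t1}. \hfill $\Box$

\subsection{Regularity of the solutions}

\begin{Th} \label{t2}
Let $\D$ be a bounded Lipschitz domain of conical type, and let $G$ be $\D$ or one of its limit domains. Suppose that $u$ is a weak solution of the
Navier--Stokes system in $G\times[0,T]$ with the no-slip condition, and that
\[
\|u(0)\|_2\le M_0,\qquad \|u(t)\|_3\le M_0\ \mbox{ for almost all }t\in(0,T).
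\]
Then for every $t_0\in(0,T)$,
\[
\sup_{t_0\le t\le T}\|\nabla u(t)\|_2\le C
\]
with a constant $C$ depending only on $\D$, $M_0$ and $t_0$. Furthermore, $u$ is analytic on $(0,T]$ with values in $V(G)$, and it is bounded and H\"older
continuous in $\overline G\times[t_0,T]$.
\end{Th}

P r o o f.
By Lemma \ref{l9}, all such solutions satisfy (\ref{M}) on $[t_0/2,T]$ with the same $M$. If the estimate were false, there would be solutions $u_k$ and times
$t_k\ge t_0$ with $N_k(t_k)\to\infty$. Lemma \ref{l12} would then give an element of ${\cal W}$, contrary to Lemma \ref{l14}.

By this estimate, with $t_0/2$ in place of $t_0$, and Lemma \ref{l3}, $u$ is analytic in $t$, and $\|\partial_tu\|_2$ is bounded on $[t_0,T]$. The equation and
(\ref{bs}) give
\[
\|Au\|_2\le\|\partial_tu\|_2+c\,\|\nabla u\|_2^{3/2}\,\|Au\|_2^{1/2}.
\]
Hence $\|Au\|_2$ is bounded too. By Lemma \ref{l2}, $\nabla u(t)$ is bounded in $L_{q_0}$ with $q_0>3$. Thus, $u$ is bounded and H\"older continuous in $x$, uniformly in $t$.
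Since $u$ is Lipschitz continuous in $t$ with values in $L_2$, interpolation gives the H\"older continuity in $t$. \hfill $\Box$ \\

In particular, if a strong solution in a bounded convex domain, a Lipschitz polyhedron or a Lipschitz domain with conical points ceases to exist at a
finite time $T$, then
\[
\limsup_{t\to T}\|u(t)\|_{L_3(\D)}=\infty.
\]

\begin{thebibliography}{99}
\bibitem{ab-20} D. Albritton, T. Barker, Localised necessary conditions for singularity formation in the Navier--Stokes equations with curved
boundary, J. Differential Equations 269 (2020); arXiv:1811.00507.
\bibitem{ang-90} S. B. Angenent, Nonlinear analytic semiflows, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.
\bibitem{bs-17} T. Barker, G. Seregin, A necessary condition of potential blowup for the Navier--Stokes system in half-space, Math. Ann. 369 (2017);
arXiv:1508.05313.
\bibitem{bs-95} R. M. Brown, Z. Shen, Estimates for the Stokes operator in Lipschitz domains, Indiana Univ. Math. J. 44 (1995), 1183--1206.
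\bibitem{cal-90} C. P. Calder\'on, Existence of weak solutions for the Navier--Stokes equations with initial data in $L^p$, Trans. Amer. Math. Soc. 318
(1990), 179--200.
\bibitem{ess-03} L. Escauriaza, G. Seregin, V. \v Sver\'ak, $L_{3,\infty}$-solutions of the Navier--Stokes equations and backward uniqueness, Russian
Math. Surveys 58 (2003), 211--250.
\bibitem{ft-79} C. Foias, R. Temam, Some analytic and geometric properties of the solutions of the evolution Navier--Stokes equations, J. Math. Pures
Appl. 58 (1979), 339--368.
\bibitem{galdi} G. P. Galdi, An Introduction to the Mathematical Theory of the Navier--Stokes Equations, 2nd ed., Springer, New York, 2011.
\bibitem{gkp-13} I. Gallagher, G. S. Koch, F. Planchon, A profile decomposition approach to the $L^\infty_t(L^3_x)$ Navier--Stokes regularity criterion,
Math. Ann. 355 (2013), 1527--1559.
\bibitem{kahane-69} C. Kahane, On the spatial analyticity of solutions of the Navier--Stokes equations, Arch. Rational Mech. Anal. 35 (1969), 386--405.
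\bibitem{kk-11} C. E. Kenig, G. S. Koch, An alternative approach to regularity for the Navier--Stokes equations in critical spaces, Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire 28 (2011), 159--187.
\bibitem{kr-16} V. Kozlov, J. Rossmann, On the nonstationary Stokes system in a cone, J. Differential Equations 260 (2016); arXiv:1512.03190.
\bibitem{kr-inf} V. Kozlov, J. Rossmann, On the nonstationary Stokes system in a cone: asymptotics of solutions at infinity, arXiv:1803.01642.
\bibitem{kr-vertex} V. Kozlov, J. Rossmann, On the behavior of solutions of the nonstationary Stokes system near the vertex of a cone, arXiv:1803.11025.
\bibitem{ls-12} L. Li, V. \v Sver\'ak, Backward uniqueness for the heat equation in cones, Comm. Partial Differential Equations 37 (2012);
arXiv:1011.2796.
\bibitem{ms-06} A. S. Mikhailov, T. N. Shilkin, $L_{3,\infty}$-solutions to the 3D-Navier--Stokes system in the domain with a curved boundary, Zap.
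Nauchn. Sem. POMI 336 (2006), 133--152.
\bibitem{nrs-96} J. Ne\v cas, M. R\r u\v zi\v cka, V. \v Sver\'ak, On Leray's self-similar solutions of the Navier--Stokes equations, Acta Math. 176
(1996), 283--294.
\bibitem{rrs-16} J. C. Robinson, J. L. Rodrigo, W. Sadowski, The Three-Dimensional Navier--Stokes Equations, Cambridge University Press, 2016.
\bibitem{ser-05} G. Seregin, On smoothness of $L_{3,\infty}$-solutions to the Navier--Stokes equations up to boundary, Math. Ann. 332 (2005), 219--238.
\bibitem{serrin-62} J. Serrin, On the interior regularity of weak solutions of the Navier--Stokes equations, Arch. Rational Mech. Anal. 9 (1962),
187--195.
\bibitem{shen-12} Z. Shen, Resolvent estimates in $L^p$ for the Stokes operator in Lipschitz domains, Arch. Ration. Mech. Anal. 205 (2012), 395--424.
\bibitem{shen-26} Z. Shen, Resolvent estimates for the Stokes operator in a three-dimensional Lipschitz domain, arXiv:2609.02552.
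\bibitem{simon-79} B. Simon, The definition of molecular resonance curves by the method of exterior complex scaling, Phys. Lett. A 71 (1979), 211--214.
\bibitem{tol-18} P. Tolksdorf, On the $L^p$-theory of the Navier--Stokes equations on three-dimensional bounded Lipschitz domains, Math. Ann. 371 (2018);
arXiv:1703.01091.
\end{thebibliography}

\end{document}
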